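# Branch and bound solves the random asymmetric TSP in polynomial time

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be an $n\times n$ matrix of i.i.d. nonnegative costs. An *assignment* is a permutation $\pi$ of $[n]$, viewed as the set of arcs $(i,\pi(i))$. Its cost is $X(\pi)=\sum_iX_{i\pi(i)}$. A *tour* is an assignment with one cycle. Write $\mathrm{AP}$ and $\mathrm{OPT}$ for the least costs of an assignment and of a tour.

**Previous results.** For uniform costs, Karp [K] proved that $\mathrm{OPT}-\mathrm{AP}=o(1)$ with high probability (w.h.p.). After improvements including [DF], Frieze and Sorkin [FS] showed that this difference is $O(\log^2n/n)$ w.h.p. and has mean $\Omega(1/n)$. They deduced an exact algorithm running in time $e^{\tilde O(\sqrt n)}$ w.h.p.

To my knowledge, the best running time stated in the literature is $e^{\log^{2+o(1)}n}$, by Bell and Frieze [BF]. They leave open whether branch and bound can run in polynomial time w.h.p., a question going back to Bellmore and Malone [BM]. We show that it can.

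**Theorem 1.** Suppose the costs have density $\kappa+O(x^\beta)$ as $x\downarrow0$, where $\kappa>0$ and $\beta>1/2$.

1. The deterministic algorithm below always returns an optimal tour. W.h.p. it uses at most $n^{K_0}$ arithmetic operations, where $K_0$ is an absolute constant.
2. The quantity $n(\mathrm{OPT}-\mathrm{AP})$ is bounded in probability.

This covers all the distributions in [BF] and needs no tail assumption. We do not optimize $K_0$, and we make no claim about expected running time.

**The algorithm.** Put $\ell_*=\sqrt n/\log^{5/4}n$. A node is an assignment problem with some arcs forbidden or forced, and its *value* is its optimal cost. Start with the unconstrained problem, marked *primary*. Repeatedly remove a node of least value, and let $\pi$ be its optimum.

1. If $\pi$ is a tour, output it.
2. If the node is primary and a shortest cycle of $\pi$ has length at most $\ell_*$, create one primary child for each arc of that cycle, forbidding that arc.
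3. Otherwise create $n$ *secondary* children. The $j$th forces the arcs of $\pi$ in rows $1,\dots,j-1$ and forbids its arc in row $j$. This is Murty's partition [M].

Infeasible children are discarded. Every tour remains feasible in some waiting node, so the output is optimal. Each node takes polynomial time.

**Outline.** Section 3 describes near-optimal assignments. Sections 4 and 5 bound the cost of removing short cycles. Section 6 produces many very different near-optimal assignments. Section 7 counts primary nodes by running the branching backwards, which also shows that they behave like fresh random instances. Section 8 finds a tour among the assignments of Section 6.

The column symmetry used throughout is from [K], and conditioning on an optimal basis is as in [FS, BF]. We use no lemma from these papers; see the remark ending Section 6.

## 2. Conventions

Until the last step, **the entries are exponential with mean $n$**. Put $L=\log n$. The letters $c,C$ denote positive absolute constants, and $n$ is large. Let $d(\pi,\pi')$ be the number of rows where $\pi$ and $\pi'$ differ. Let $\mu$ be the optimal assignment. For a set $E$ of arcs, $X-E$ is the matrix with those entries replaced by $\infty$, and $\mu_E$ is its optimum. Optima are almost surely unique.

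We use two published results.

* $\mathrm{AP}/n\to\zeta(2)<2$ in mean and in probability [A, W].
* An even permutation of $s$ points that moves $m>0$ of them is a product of two $s$-cycles in at most $2(s-1)!/m$ ways (Zagier [Z]; see also [CR, §3]).

**Shuffling.** We may write $X_{i,\phi(b)}=Y_{ib}$, where $Y$ has the law of $X$ and $\phi$ is an independent uniform permutation. An assignment determined by $Y$ then becomes a uniform permutation. In particular, $\mu$ has at most $2L$ cycles w.h.p.

**Depots.** Let $R\subseteq[n]$, and call its elements *depots*. Let $\mathcal F_R$ be the family of assignments all of whose cycles meet $R$. Let $\pi^R$ be the first-return map of $\pi$ on $R$. For $R=[s]$, write $\mathcal F_s$ for the family, $\pi_s$ for its optimum and $Z_s$ for its optimal cost.

Permuting the columns in $R$, or the rows in $R$, preserves $\mathcal F_R$. So the return map of its optimum is uniform, even conditionally on any event invariant under these column permutations. All cycles of a uniform permutation of $N$ points meet a given $s$-set with probability $s/N$. Hence, for $R\subseteq R'$,

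$$\Pr(\mathcal F_R\text{ and }\mathcal F_{R'}\text{ have the same optimum})=|R|/|R'|.\tag{1}$$

For a depot $v$, let $S_v$ be the set of rows on the path of $\pi_s$ from $v$ up to, but excluding, the next depot. Then

$$\Pr(|S_v|\le m)\le \frac1s+\frac{sm}{n-s}.\tag{2}$$

Indeed, by (1) we may replace $R$ by $R\setminus\{v\}$ at the price $1/s$. Then $v$ is exchangeable with the other non-depots, and at most $sm$ of these lie within $m$ steps before a depot.

Finally, put $s_*=\lceil\sqrt n\rceil$. Let $\mathcal F^+$ consist of the members of $\mathcal F_{s_*}$ with an odd number of cycles. Denote its optimum by $\pi^+$ and its optimal cost by $Z^+$. Even column permutations show that the return map of $\pi^+$ is uniform in its parity class. So (2) also holds for $\pi^+$.

## 3. The assignment problem near its optimum

The *gap* of an assignment is $\gamma(\pi)=X(\pi)-\mathrm{AP}$. The *regret* of a row is the least gap of an assignment differing from $\mu$ in that row.

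**Proposition 2.** Let $L\le h\le L^3$. With probability at least $1-e^{-h}$, the matrix is *$h$-tame*, meaning:

* **(T0)** All regrets are at most $Ch$. There are optimal duals, satisfying $X_{ij}\ge u_i-w_j$ with equality on $\mu$, for which all $u_i-w_j\le Ch$.
* **(T1)** $\sum_\pi\exp\big(-\gamma(\pi)\sqrt{n/h}+c\,d(\pi,\mu)^2/n\big)\le e^{Ch}$.
* **(T2)** Forbidding any one arc changes the optimum in at most $C\sqrt{nh}$ rows.
* **(T3)** For all $\delta\in[L^{38}/\sqrt n,1]$, at least $c\delta n$ rows have regret at most $\delta$.

**Proof.** *Step 1: an exact description.* Let $i(j)=\mu^{-1}(j)$ and $o=\mu(n)$. Let $w_j$ be the least cost of matching rows $1,\dots,n-1$ to the columns other than $j$, shifted so that $\min_jw_j=0$.

Give the arc $j\to k$ the length $X_{i(j)k}-X_{i(j)j}$. Then $w_j-w_o$ is the distance from $j$ to $o$. Let $f(j)$ be the next vertex on the shortest path, and put $f(o)=o$. (This tree also appears in [CSS].) Define

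$$u_j=X_{i(j)j}+w_j,\qquad r_{jk}=X_{i(j)k}+w_k-u_j .$$

Then $r\ge0$ and $r_{jj}=r_{jf(j)}=0$. The assignment $i(j)\mapsto\tau(j)$ has gap $\sum_jr_{j\tau(j)}$. The regret of $i(j)$ is the least $r$-cost of a non-loop cycle through $j$.

Number the columns so that $0=w_1<\dots<w_n$, and put

$$\Psi(u)=\frac1n\sum_k(u-w_k)^+,\qquad \nu(u)=\#\{k:w_k\le u\}=n\Psi'(u).$$

For fixed $\mu$ and $f$, the $2n-1$ entries with $r=0$ form a spanning tree of the bipartite graph. They correspond to $(u,w)$ by a linear map of determinant $\pm1$. The only constraints are $X\ge0$ and $r\ge0$. So $(w,u,f)$ has density proportional to

$$\mathbf 1\{f\in\mathcal T\}\prod_je^{-\Psi(u_j)}\,\mathbf 1\{u_j\ge\max(w_j,w_{f(j)})\},$$

where $\mathcal T$ is the set of maps with exactly one cycle, a loop. Given $(w,u,f)$, each remaining $r_{jk}$ is $(w_k-u_j)^+$ plus an independent exponential of mean $n$.

Define the *free model* by keeping the law of $w$ and, given $w$, dropping the condition $f\in\mathcal T$. The pairs $(u_j,f(j))$ are then independent given $w$. The variable $\Psi(u_j)-\Psi(w_j)$ is exponential of mean 1, and $f(j)$ is uniform on $[\nu(u_j)]$. The probability that $f(j)=k$ is

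$$P_{jk}=\frac{q_{\max(j,k)}}{D_j},\qquad q_k=\int_{w_k}^\infty e^{-\Psi(u)}du,\qquad D_j=\sum_kq_{\max(j,k)}=ne^{-\Psi(w_j)} .$$

For each $k\ge2$, the Laplacian with edge weights $q_{\max(j,l)}$ has the eigenvector $(1,\dots,1,-(k-1),0,\dots,0)$, with $k-1$ ones, and eigenvalue $D_k$. By the matrix-tree theorem, the free probability of $\mathcal T$ given $w$ is

$$\Big(\sum_oq_o\Big)\cdot\frac1n\prod_{k\ge2}D_k\Big/\prod_jD_j=\frac1n .$$

Thus **the true probability of an event is at most $n$ times its free probability**. Also, $w$ has density proportional to $\prod_jD_j$. So the spacings $w_{k+1}-w_k$ are independent exponentials of rates $k(n-k)/n$, which recovers a theorem of [NPS].

*Step 2: the chain $P$.* Put $H=\lceil n/2\rceil$. The increments $\Psi(w_{k+1})-\Psi(w_k)$ have rates $n-k$, so $\mathbb Ee^{n\Psi(w_k)/4}\le2^k$ for $k\le H$. Except with probability $Ce^{-\sqrt n}$, therefore,

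$$\Psi(w_k)\le4(k+\sqrt n)/n\qquad(k\le H).$$

Fix such a $w$ and work in the free model. Call $j$ *high* if $\nu(u_j)\ge H$.

(a) Each vertex is high with probability at least $e^{-3}$. Hence $P_{jk}\ge e^{-3}/n$ for all $j$ and all $k\le H$.

(b) Independent $P$-walks from fixed starts, with $t$ steps in total, visit no vertex twice with probability at most $Ce^{-ct^2/n}$. Indeed, by (a) each step is, with constant probability, a fresh uniform sample from $[H]$. Apply the Chernoff and birthday bounds.

(c) A walk started uniformly in $[H]$ is at a given vertex at a given time with probability at most $C/n$. This holds because the stationary weights $D_j/n$ are at most 1, and at least $e^{-3}$ on $[H]$.

(d) We have $P_{yx}\le P_{xx}$ and $\operatorname{tr}P\le C$. For $y<x$, the first claim follows from $D_y\ge D_x$. For $y\ge x$, we have $P_{yx}=\mathbb E[1/\nu(u_y)]$, which decreases with $y$. For the trace, $\Pr(\nu(u_x)\le k)$ vanishes when $x>k$ and is always at most $\Psi(w_{k+1})$. Summation by parts gives
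$$\operatorname{tr}P\le1+\sum_{k<n}\frac{\min(1,\Psi(w_{k+1}))}{k+1}\le C .$$

*Step 3: (T0) and (T2).* The law of the spacings gives $\mathbb Ee^{w_n/4}\le n^C$. So, except with probability $e^{-2h}$, we have $w_n\le Ch$ and every row has two entries at most $Ch$. This bounds every $u_j-w_k$. It also bounds the regret $\min_{b\ne o}r_{ob}$ of row $n$.

Forbidding $(n,o)$ changes $\mu$ along a path of $f$. By (b), all such paths have length at most $C\sqrt{nh}$, except with true probability $e^{-2h}$. By symmetry, a union bound covers all rows, after increasing $C$.

*Step 4: (T1).* Put $T=\sqrt{h/n}$. Since $\Psi'\le1$,

$$\mathbb E\big[e^{-(w_k-u_j)/T};\,u_j<w_k\big]\le\frac T{1-T}\Pr(u_j\ge w_k).$$

Also $\Pr(u_j\ge w_k)\le nP_{jk}$, and an exponential $\xi$ of mean $n$ satisfies $\mathbb Ee^{-\xi/T}\le T/n$. Hence $\mathbb Ee^{-r_{jk}/T}\le P_{jk}/(1-T)$ for $j\ne k$.

Now sum $\prod_{j:\tau(j)\ne j}P_{j\tau(j)}$ over the permutations $\tau$ moving exactly $d$ points. Order the nontrivial cycles and choose a start $x$ in each. Bound each closing step by $P_{xx}$. There remain at least $d/2$ steps, to which (b) applies. The sum is at most

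$$Ce^{-cd^2/n}\sum_k\frac{(\operatorname{tr}P)^k}{k!}\sum_{l_1+\dots+l_k=d}\frac1{l_1\cdots l_k}
=Ce^{-cd^2/n}\,[z^d](1-z)^{-\operatorname{tr}P}\le n^Ce^{-cd^2/n}.$$

The rows of $r$ are independent, and $(1-T)^{-d}\le e^{cd^2/(2n)+Ch}$. So the sum in (T1), with $c$ halved, has free expectation at most $e^{Ch}$. Apply Markov's inequality.

*Step 5: (T3).* Put $k_0=\lceil L^4\rceil$. Each assertion in this step fails with probability at most $e^{-ck_0}$, which suffices.

Choose small constants $c_1$ and then $c_2$. For $k_0\le k\le c_2n$, put $\lambda_k=\lfloor c_1\sqrt{n/k}\rfloor$. Take an i.i.d. uniform sequence in $[H]$. From each of its first $k$ terms, follow $f$ for $2\lambda_k$ vertices. We claim:

$(\ast)$ For every such $k$, at least $0.9k$ of these segments are self-avoiding, mutually disjoint, and have at least $\lambda_k/50$ high vertices in each half.

Expose the segments in turn. Each follows $P$ until it meets an exposed vertex. By (c) and (d), it meets an earlier segment or itself with probability at most $Ck\lambda_k^2/n\le0.01$. By (a), it has too few high vertices with probability at most $0.01$. Chernoff's bound proves $(\ast)$.

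Put $\lambda=\lambda_{k_0}$. Call a vertex *deep* if its segment of $2\lambda$ vertices is self-avoiding and has at least $\lambda/50$ high vertices in its second half. Call a vertex *long* if its forward orbit contains at least $\lambda/50$ high vertices. The first $\lambda$ vertices on the orbit of a deep vertex are long. At least $0.8H$ vertices of $[H]$ are deep, since otherwise $(\ast)$ would fail with conditional probability at least $1/2$.

By (b), the expected number of families of $k_0^2$ disjoint self-avoiding segments of $\lambda$ vertices is at most $Cn^{k_0^2}e^{-ck_0^3}$. So there is no such family. Take a maximal disjoint family of these segments with deep starts. Every deep vertex flows under $f$ into the last vertex of one of them. Thus some long vertex $z$ lies on the orbits of at least $0.8H/k_0^2$ vertices of $[H]$.

An arc from a high vertex to $[H]$ has $r$-cost at most the first point of an independent Poisson process of rate $1/n$. Put $\varepsilon_t=2^tk_0^4/\sqrt n$. A given long vertex fails to reach $z$ at cost at most $\varepsilon_0$ with probability at most $\exp(-c\lambda\varepsilon_0/k_0^2)$. So all long vertices reach $z$ at that cost.

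We now grow sets $V_t$ of high vertices within distance $2\varepsilon_t$ from $z$. Let $V_0$ be the set of high vertices on the orbit of $z$. Suppose that $|V_{t-1}|=N$ and $\varepsilon_t\le c_2$. On arcs from $V_{t-1}$ to $[H]$, there are at least $k=\lceil N\varepsilon_t/8\rceil\ge k_0$ Poisson points in $(\varepsilon_{t-1},\varepsilon_t]$. Their heads are fresh uniform samples. By $(\ast)$ and Chernoff's bound, at least $0.6k$ of the first $k$ are deep and start segments as in $(\ast)$.

Let $V_t$ be the set of high vertices in the first halves of these segments. All of them are long, and

$$|V_t|\ge c\sqrt{N\varepsilon_tn}\ge\min(4N,\;c^2\varepsilon_tn/4).$$

By induction, $|V_t|\ge\min(4^t\lambda/50,\;c^2\varepsilon_tn/4)$. The second term is the smaller once $\varepsilon_t\ge k_0^9/\sqrt n$. Every vertex of $V_t\setminus\{z\}$ lies on a closed walk through $z$ of cost at most $3\varepsilon_t$. This proves (T3). ∎

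We record three consequences. First, (T1) gives

$$\#\{\pi:\gamma(\pi)\le\delta\}\le e^{Ch+\delta\sqrt{n/h}},\qquad d(\pi,\mu)\le C\sqrt{nh}+C\big(n^{3/2}\gamma(\pi)/\sqrt h\big)^{1/2}.\tag{3}$$

Second, (T0) gives **locality**. Suppose $X$ is $h$-tame, $B>Ch$, and $X'$ agrees with $X$ wherever either entry is at most $B$. Then the two matrices have the same assignments of gap at most $B-Ch$, with the same costs. In particular, replacing entries larger than $n$ by $\infty$ preserves tameness.

Third, the entries in a fixed set $E$ all exceed $n$ with probability $e^{-|E|}$, independently of $X-E$. So $X-E$ fails to be $h$-tame with probability at most $e^{|E|-h}$. By a union bound, w.h.p.

$$X-E\text{ is }5L^2\text{-tame for every }E\text{ with }|E|\le2L.\tag{4}$$

## 4. Breaking the short cycles of $\mu$

Let $A_\ell$ be the least cost of an assignment that contains no cycle of $\mu$ of length at most $\ell$. Let $\mathcal I=\{\frac54,2,\frac{11}4,\dots,38\}$, with steps of $\frac34$. For $a\in\mathcal I$, put

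$$\ell(a)=\sqrt n\,L^{-a},\qquad s(a)=\lceil\sqrt n\,L^{a+0.05}\rceil .$$

List the cycles of $\mu$ of length at most $\ell(38)$ as $Q_1,Q_2,\dots$, by increasing length, breaking ties at random. Let $\Delta_j$ be the increase in optimal cost when we prohibit the cycle $Q_j$, having already prohibited $Q_1,\dots,Q_{j-1}$.

**Lemma 3.** The sum $\sum_j\Delta_j$ is bounded in probability, and w.h.p. $\sum_j|Q_j|\Delta_j\le CL$.

**Proof.** Shuffle. Condition on a matrix $Y$ satisfying (4), on the cycle lengths of $\mu$ (at most $2L$ of them), and on $Q_1,\dots,Q_{j-1}$. The current optimum is $\mu_E$, where $E$ has one arc from each earlier cycle.

The rows of $Q_j$ form a uniform subset of the remaining $n-o(\sqrt n)$ rows. If one of them has regret at most $\delta$ in $X-E$, then $\Delta_j\le\delta$. By (T3),

$$\Pr(\Delta_j>\delta\mid\text{past})\le e^{-c\delta|Q_j|}\qquad(1/\ell(38)\le\delta\le1).$$

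So the variables $|Q_j|\min(\Delta_j,1)$ have uniform conditional exponential tails, and their sum is at most $CL$ w.h.p. The expected number of $m$-cycles is $1/m$, so $\sum_j\min(\Delta_j,1)$ is bounded in probability. Moreover, some cycle longer than $\ell$ has $\Delta_j>1$ with probability at most $\sum_{m>\ell}e^{-cm}+o(1)$.

It remains to show that $A_\ell-\mathrm{AP}$ is bounded in probability for fixed $\ell$. The rows on cycles of length at most $\ell$ form a set of expected size $\ell$, independent of $Y$. So it suffices to show that $\mu$ can be changed in $t$ fixed rows at a cost bounded in probability.

Write each of these rows as the entrywise minimum of two independent rows with exponential entries of mean $2n$. Each of the $2^t$ ways of keeping one copy per row increases AP. The expected increase is at most $2t$, because in law it doubles $t$ rows.

In each row, keep the copy that did not supply the entry used by $\mu$. W.h.p. no entry in these rows has both copies below $n^{1/3}$, while the entries of $\mu$ are $O(L)$. Reusing one of these $t$ arcs would thus increase the cost by at least $n^{1/3}-O(L)$. So w.h.p. the new optimum avoids them all. ∎

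**Lemma 4.** Let $a\in\mathcal I$ with $a\ge2$, and put $s=s(a)$. W.h.p.:

1. $Z_s\le A_{\ell(a)}\le\mathrm{AP}+CL^3$.
2. Every $\pi\in\mathcal F_s$ satisfies $d(\pi,\mu)\le C\sqrt nL^2+n^{3/4}(X(\pi)-Z_s)^{1/2}$.
3. If $a=2$, any two members of $\mathcal F_s$ of cost at most $Z_s+L^3/\sqrt n$ are at distance at most $\sqrt nL^{1.1}$.

**Proof.** Call a cycle of $\mu$ *bad* if it misses $[s]$. Let $\mathcal A\supseteq\mathcal F_s$ be the family of assignments containing no bad cycle. Its optimum $\mu'$ equals $\mu_E$ for some $E$ with $|E|\le2L$. By (4), the arcs of $\mu'$ cost at most $CL^2$, and $d(\mu',\mu)\le C\sqrt nL^2$.

We first show that w.h.p. $\mu'\in\mathcal F_s$, so that $\mu'=\pi_s$.

Let $V$ be the union of the bad cycles. Then $\mathbb E|V|\le n/s$, so w.h.p. $|V|\le\sqrt n/L^2$. Given $Y$ and $|V|$, the set $V$ is a uniform subset of $[n]\setminus[s]$. W.h.p. only $O(nL^2)$ entries are at most $CL^2$. Each one outside $\mu$ has both ends in $V$ with probability $O(1/(nL^4))$. So w.h.p. none does, and then $\mu'$ has no cycle inside $V$.

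Any other cycle of $\mu'$ missing $[s]$ contains an arc of $\mu'\setminus\mu$ whose head is outside $V$. Condition on $Y$ and on the values of $\phi$ along the bad cycles. This fixes $\mu'$ as an assignment of $Y$. The other $N=n-|V|$ values of $\phi$ are uniform, conditioned on creating no further bad cycle. That event has probability $s/N$.

Fix such an arc. Without this last conditioning, its $\mu'$-cycle uses exactly $t$ unrevealed values and misses $[s]$ with probability at most $N^{-1}(1-s/N)^{t-1}$. Given those $t$ values, the conditioning event has probability $0$ or $s/(N-t)$. So the conditional probability that the cycle misses $[s]$ is at most

$$\sum_{t\le N-s}\frac{(1-s/N)^{t-1}}{N-t}\le\frac3s .$$

There are only $C\sqrt nL^2=o(s)$ such arcs. Hence $\mu'=\pi_s$ w.h.p.

*Part 1.* The expected number of bad cycles of length $m$ is at most $e^{-ms/n}/m$. So w.h.p. none is longer than $\ell(a)$, which gives the first inequality. The second follows from (4) and (T0).

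*Part 2.* Let $E$ consist of one arc omitted by $\pi$ from each bad cycle. Then $\mu_E\in\mathcal A$, so $X(\mu_E)\ge Z_s$. Bound $d(\pi,\mu_E)$ by (3) for $X-E$, and $d(\mu_E,\mu)$ by (T2).

*Part 3.* We use an isolation argument in the style of [MVV]. Put $\delta=L^3/\sqrt n$ and $\ell=\sqrt n/L^4$. Call an arc $e$ *ambiguous* if it lies on a cycle of $\mu$ of length at most $\ell$, is omitted by $\mu'$, and belongs to a member of $\mathcal A$ of cost at most $X(\mu')+\delta$.

Fix all entries except $X_e$. If $e\in\mu$, then $\mu$ is the cheapest assignment containing $e$, so $\mu$ and $\mathcal A$ are already determined. Ambiguity then confines $X_e$ to an interval of length $\delta$. By shuffling, the expected number of arcs $e$ lying on a cycle of length at most $\ell$ in the cheapest assignment containing $e$ is at most $n\ell$. So the expected number of ambiguous arcs is at most $\delta\ell=o(1)$.

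Let $E_0$ consist of one arc omitted by $\mu'$ from each bad cycle of length at most $\ell$. W.h.p. every $\pi$ in part 3 avoids $E_0$. The number of longer bad cycles has mean $O(\log L)$, so it is at most $L^{0.05}$ w.h.p. In the proof of part 2 we may thus take $E\supseteq E_0$ with $|E\setminus E_0|\le L^{0.05}$. This gives $d(\pi,\mu_{E_0})\le C\sqrt nL^{1.05}$. ∎

## 5. Reducing the number of depots to $\sqrt n$

Fix a family $\mathcal F$ of assignments, with optimum $\pi$ and optimal cost $Z$. For an arc $e$, let $\pi_e$ be the cheapest member containing $e$, and put $W_e=X(\pi_e)-X_e$ (or $\infty$ if there is no such member). Neither depends on the row of $e$. Call $e\notin\pi$ *active* if $W_e\le Z$.

**Lemma 5.** Let $g(\pi,\pi')\in[0,n]$ and a set of rows $S(\pi)$ be deterministic functions of their arguments. Let $d_S(\pi,\pi')$ count the rows of $S(\pi)$ where $\pi$ and $\pi'$ differ. Call $\pi'\in\mathcal F\setminus\{\pi\}$ a *witness* if $X(\pi')-Z<g(\pi,\pi')$. Let $\mathcal B$ be the event that there is no witness. Then

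$$\mathbb E\Big[\mathbf 1_{\mathcal B}\sum_{\substack{e\text{ active}\\ \operatorname{row}(e)\in S(\pi)}}\frac{g(\pi,\pi_e)}{d_S(\pi,\pi_e)}\Big]\le2n .$$

**Proof.** Fix $e$ and all other entries. Let $\pi$ be the best member avoiding $e$, and put $\theta=X(\pi)-W_e$. The term for $e$ vanishes unless $X_e>\theta\ge0$ and no member avoiding $e$ is a witness.

In that case, for $X_e\in(\theta,\theta+g(\pi,\pi_e))$, the optimum is $\pi$ and the cheapest witness $\pi^*$ is $\pi_e$. This interval has probability at least $\frac{g(\pi,\pi_e)}{2n}\Pr(X_e>\theta)$. So the expectation of the term for $e$ is at most

$$2n\,\mathbb E\Big[\frac{\mathbf 1\{\pi^*\text{ exists},\ e\in\pi^*\setminus\pi,\ \operatorname{row}(e)\in S(\pi)\}}{d_S(\pi,\pi^*)}\Big].$$

These fractions sum over $e$ to at most 1. ∎

Now take $\mathcal F=\mathcal F_s$, with $s_*\le s\le s(38)$ and $R=[s]$. For a non-depot $i$, any $B>0$ and any $\epsilon\ge n^{-1/2}$,

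$$\Pr(Z\le4n,\ X_{i\pi(i)}>B)\le\frac5B,\qquad \Pr(Z\le4n,\ \text{row }i\text{ has}<\epsilon^2n\text{ active arcs})\le7\epsilon.\tag{5}$$

The first bound follows from symmetry among non-depots. For the second, few active arcs means that $(i,\pi(i))$ is among the $\epsilon^2n+1$ arcs of row $i$ with least $W$. One of those costs at most $1/\epsilon$ with probability at most $2\epsilon$. Combine this with the first bound for $B=1/\epsilon$.

Put $\Omega=L^{0.01}$. Call a depot $v$ *frozen* if no $\pi'\in\mathcal F_s$ satisfies both

$$\pi'^R(v)\ne\pi^R(v)\qquad\text{and}\qquad X(\pi')-Z<\Omega\,\frac{s+d(\pi,\pi')}n .$$

**Lemma 6.** Uniformly in $s$, we have $\Pr(v\text{ is frozen},\ Z\le4n)=O(\Omega^{-1/14})$.

**Proof.** Put $\epsilon=\Omega^{-1/7}$ and $\omega=\epsilon^{-4}$. Fix a non-depot $i$. For columns $b_0,b$, put $\alpha=\pi_{(i,b_0)}$ and $\alpha'=\pi_{(i,b)}$. Let $v$ be the depot starting the $\alpha$-path through $i$. Call $(b_0,b)$ *nice* if

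* $\alpha^R(v)\ne\alpha'^R(v)$, and
* $\alpha$ and $\alpha'$ differ in at most $\omega(1+d(\alpha,\alpha')/s)$ rows of that path.

*Claim.* Distinct $b_0,b\notin R\cup\{i\}$ form a nice pair with probability $1-O(1/\omega)$.

To prove this, first define $\alpha,\alpha'$ using the larger depot set $R'=R\cup\{i,b_0,b\}$, and cut both into paths at $R'$. Their joint law is invariant under permuting the rows in $R\cup\{b_0,b\}$, and separately under permuting the columns in $R\cup\{i\}$.

We may therefore fix the paths and assign these labels at random. That is, choose a uniform end $y$ to be labelled $i$ among $s+1$ eligible ends. Independently, choose distinct starts $x_0,x$ to be labelled $b_0,b$ among $s+2$ eligible starts. Let $v$ be the start of the $\alpha$-path ending at $y$. Each of the following holds with probability $1-O(1/s)$:

* In both assignments, the paths from $x_0$ and $x$ finish at eligible ends other than $y$.
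* The $\alpha'$-path from $v$ finishes at an eligible end.
* The $\alpha$-end of $x_0$ differs from the $\alpha'$-ends of $v$ and of $x$.

The first condition puts $\alpha,\alpha'$ in $\mathcal F_R$, so they are the assignments originally defined. It also shows that $\alpha^R(v)$ is the $\alpha$-end of $x_0$. By the second, $\alpha'^R(v)$ is the $\alpha'$-end of $v$ or of $x$. By the third, the two returns differ.

The $\alpha$-path through $i$ consists of row $i$ and two paths, each uniform among at least $s$ choices. So it contains at most $1+2d(\alpha,\alpha')/s$ differing rows in expectation. Markov's inequality proves the claim.

Niceness does not depend on row $i$, and only $O(sn)$ pairs were excluded in the claim. Hence

$$\mathbb E\big[\mathbf 1\{X_{i\pi(i)}\le1/\epsilon\}\cdot\#\{b:(\pi(i),b)\text{ is not nice}\}\big]\le\frac1{\epsilon n}\cdot\frac{Cn^2}\omega=C\epsilon^3n .$$

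For each depot $v$, apply Lemma 5 with $S=S_v$, taking $g=\Omega(s+d)/n$ if the return of $v$ changes and $g=0$ otherwise. For nice pairs, $g/d_S\ge\Omega s/(\omega n)$. Let $F_i$ be the event that $i$ lies on the path of a frozen depot. Summing over $v$ and using symmetry among non-depots gives

$$\mathbb E\big[\mathbf 1_{F_i}\cdot\#\{b:(i,b)\text{ is active and }(\pi(i),b)\text{ is nice}\}\big]\le3n\omega/\Omega=3\epsilon^3n .$$

These two bounds and (5) give $\Pr(F_i,\ Z\le4n)=O(\epsilon)$. So on the event $Z\le4n$, the paths of frozen depots have expected total length $O(\epsilon n)$. By symmetry among depots,

$$\Pr\big(v\text{ is frozen},\ Z\le4n,\ |S_v|>\sqrt\epsilon\,n/s\big)=O(\sqrt\epsilon).$$

Shorter paths have probability $O(\sqrt\epsilon)$ by (2). ∎

**Lemma 7.** Let $s=s_*$. Let $\mathcal B$ be the event that no $\pi'\in\mathcal F_s$ of sign opposite to $\pi$ has $X(\pi')-Z<\Omega\,d(\pi,\pi')/n$. Then $\Pr(\mathcal B,\ Z\le3n)=o(1)$.

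**Proof.** Call $e$ *odd* if $\pi_e$ and $\pi$ have opposite signs. Fix a non-depot $i$. Lemma 5 with $S=[n]$, together with symmetry, gives

$$\mathbb E\big[\mathbf 1_{\mathcal B}\cdot\#\{\text{odd }e\text{ in row }i:W_e\le Z\}\big]\le3n/\Omega .$$

Adding a constant $B$ to row $i$ preserves $\mathcal B$, oddness, and the $W_e$ in that row. It increases $Z$ by $B$. The shifted matrix has density at most $e^B$ relative to the original. Hence

$$\mathbb E\big[\mathbf 1_{\mathcal B}\cdot\#\{\text{odd }e\text{ in row }i:W_e\le Z+B\}\big]\le3ne^B/\Omega .$$

Resample row $i$, and let $F$ be the event that the optimum changes sign. If some formerly active arc now costs at most $B$, the new optimum costs at most $Z+B$. On $F$, it then uses an odd arc $e$ of row $i$ with $W_e\le Z+B$. Applying (5) to the old and new matrices gives

$$\Pr(\mathcal B,\ Z\le3n,\ F)\le7\epsilon+e^{-\epsilon^2B}+\frac5B+\frac{3Be^B}\Omega .$$

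Let $n\to\infty$, then $B\to\infty$, then $\epsilon\to0$. The left side is therefore $o(1)$.

On the other hand, take a second non-depot $i'$ and add $i,i'$ to the depots. By (1), this changes the old or new optimum with probability $O(1/s)$. Fix all other rows. Let $\chi(x,y)$ be the sign of the optimum when rows $i,i'$ equal $x,y$. Then $\chi(x,y)=-\chi(y,x)$.

Let $U=\{y:\Pr_x(\chi(x,y)=1)<\epsilon\}$. Antisymmetry on $U\times U$ gives $\Pr(U)^2/2\le\epsilon\Pr(U)$, so $\Pr(U)\le2\epsilon$. The same holds for the sign $-1$. Thus, outside an event of probability $4\epsilon$, resampling row $i$ changes the sign with conditional probability at least $\epsilon$. Therefore

$$\Pr(\mathcal B,\ Z\le3n,\ F)\ge\epsilon\big(\Pr(\mathcal B,\ Z\le3n)-4\epsilon\big)-o(1).$$

As $\epsilon>0$ is arbitrary, the lemma follows. ∎

**Proposition 8.** W.h.p., $Z^+-Z_{s(a)}\le L^{a+0.1}/\sqrt n$ for all $a\in\mathcal I$.

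**Proof.** Consider the sequence $\pi_{s(38)},\pi_{s(38)-1},\dots,\pi_{s_*},\pi^+$. We have $\pi_t\ne\pi_{t-1}$ exactly when the return map of $\pi_t$ on $[t]$ fixes $t$. This has probability $1/t$. It is independent of the event that $t$ is frozen and $Z_t\le4n$, because that event is invariant under permuting the first $t$ columns.

Here $\sum_t1/t=O(\log L)$. So w.h.p. the sequence changes at most $\Omega$ times. By Lemmas 6 and 7, w.h.p. at every change from some $\pi_t$ with $Z_t\le3n$, the next family contains an assignment $\pi'$ with

$$X(\pi')-Z_t\le\Omega(t+d)/n,\qquad d=d(\pi_t,\pi').\tag{6}$$

Let $a\ge2$ and $s=s(a)$, and follow the sequence from $\pi_s$. As long as $Z_t\le Z_s+2\Omega^2s/n$, Lemma 4 gives $Z_t\le3n$ and

$$d\le C\sqrt nL^2+2n^{1/4}(3\Omega^2s+\Omega d)^{1/2}.$$

Since $s\ge\sqrt nL^{2.05}$, this forces $d\le s$. Each change thus costs at most $2\Omega s/n$. By induction $Z^+-Z_s\le2\Omega^2s/n$, which suffices.

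For $t\le s(2)$, all these assignments $\pi_t,\pi'$ satisfy the hypothesis of Lemma 4(3). So $d\le\sqrt nL^{1.1}\le s(5/4)$ in (6). The same summation proves the case $a=5/4$. ∎

## 6. Many unrelated near-optimal assignments

Put $\delta_0=L^{3/2}/\sqrt n$. Call two assignments *unrelated* if their return maps on $[s_*]$ agree in at most $s_*L^{-1/4}$ points.

**Lemma 9.** Let $\alpha$ be a uniform permutation. Let $\tau$ be a fixed permutation moving $d$ points, where $\sqrt nL^{1/3}\le d\le n^{0.6}$. Then $\alpha$ and $\alpha\tau$ are unrelated with probability at least $1-e^{-L^2}$.

**Proof.** Write $s=s_*$. By passing to first-return maps, we may assume that the ground set is $[s]\cup\operatorname{supp}\tau$. Its size lies between $d$ and $2d$.

Perform $m=\lceil L^2\rceil$ rounds. In each, choose a uniform depot $v$. Follow $\alpha$ from $v$ to a depot, and then follow $\alpha\tau$ from $v$ to a depot, exposing values of $\alpha$ as needed.

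Whenever $y$ is the chosen start of a round or a newly exposed non-depot value, mark $y$ and $\tau y$. Abort the round if either was already marked, or if a path exceeds $n^{1/4}$ steps. At most $n^{0.3}$ points are ever marked. So a round aborts with conditional probability at most

$$O(n^{0.3}/s)+2(1-s/(3d))^{n^{1/4}}\le s/d .$$

In a round that does not abort, the two paths share no value of $\alpha$, except for $\alpha(v)$ when $\tau v=v$. They can thus end at the same depot only if the fresh value $\alpha(v)$ is a depot. This has probability at most $2s/d$.

So the fraction of depots where the return maps agree has $m$th moment at most $(3s/d)^m$. Apply Markov's inequality. ∎

Let $\bar X$ be $X$ with all entries larger than $n$ replaced by $\infty$. For any matrix, let $N_\ell$ count the arcs $e$ that lie on a cycle of length at most $\ell$ in the cheapest assignment containing $e$. In this definition the entry at $e$ is treated as zero, and $e$ is not counted if no such assignment has finite cost.

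**Proposition 10.** For every fixed $p\ge1$ there is a constant $K$ such that, with probability $1-O(n^{-p})$, the matrix $\bar X$ is *good*, meaning:

* **(G1)** It is $pL$-tame, and its optimum has at most $L^2$ cycles.
* **(G2)** $N_\ell\le6n\ell$ for all integers $1\le\ell\le\sqrt n$.
* **(G3)** If its optimal cost is at most $2n$ and some member of $\mathcal F^+$ has gap at most $\delta_0$, then $\mathcal F^+$ has $n$ pairwise unrelated members of gap at most $K\delta_0$.

**Proof.** (G1) follows from Proposition 2, locality, and the identity $\mathbb E\,2^{\#\text{cycles}}=n+1$ for a uniform permutation.

For (G2), shuffle and fix $Y$. Choose $m=\lceil L^2\rceil$ independent uniform entries of $Y$. For each, follow its cycle in the cheapest assignment containing it for at most $\ell$ steps, exposing $\phi$.

The cycle can close without a new exposure only if both the chosen row and the chosen column are already exposed. At each new exposure, at most one value closes the cycle without further exposures. So the conditional probability of closing is at most

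$$(m\ell/n)^2+\ell/(n-m\ell)\le2\ell/n .$$

Thus $\mathbb E(N_\ell/n^2)^m\le(2\ell/n)^m$, and Markov's inequality gives (G2).

By locality, it suffices to prove (G3) for $X$. Choose $K_1=K_1(p)$ so that, by (3), a $pL$-tame matrix has at most $n^{K_1}$ assignments of gap at most $2\delta_0$. Let $\mathcal H$ be the set of matrices for which

* $\mathcal F^+$ has a unique optimum, of cost at most $3n$, and
* at most $n^{K_1}$ members of $\mathcal F^+$ cost within $\delta_0$ of that optimum.

A $pL$-tame $X$ satisfying the hypothesis of (G3) lies in $\mathcal H$.

Put $K_2=3(K_1+p+1)$ and $\eta=K_2L/n$. Let $\Phi_\pi$ be the bijection on matrices that applies $y\mapsto y+\eta\min(y,6)$ to the entries of $\pi$. For a matrix $D$, define

$$\mathcal S(D)=\{\pi\in\mathcal F^+:\ \Phi_\pi^{-1}D\text{ lies in }\mathcal H\text{ and has }\mathcal F^+\text{-optimum }\pi\}.$$

An assignment of cost at most $3n$ has at least $n/2$ entries at most 6. So, for $\pi\in\mathcal S(D)$, the Jacobian of $\Phi_\pi$ at $\Phi_\pi^{-1}D$ is at least $(1+\eta)^{n/2}$. The density of $X$ at $\Phi_\pi^{-1}D$ is at most $e^{6\eta}$ times its density at $D$. Changing variables for each $\pi$ and summing gives, for every $N$,

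$$\Pr\big(X\in\mathcal H,\ |\mathcal S(\Phi_{\pi^+}X)|\le N\big)\le Ne^{6\eta}(1+\eta)^{-n/2}.\tag{7}$$

Except with probability $n^{-p}$, we may thus assume that $\mathcal S=\mathcal S(\Phi_{\pi^+}X)$ has more than $n^{K_1+1}$ members. It contains $\pi^+$.

For $\pi\in\mathcal S$, put $X^\pi=\Phi_\pi^{-1}\Phi_{\pi^+}X$. For $\pi,\pi'\in\mathcal S$, the matrices $X^\pi$ and $X^{\pi'}$ differ only on $\pi\triangle\pi'$, by at most $6\eta$ per entry. Since $\pi'$ is optimal for $X^{\pi'}$,

$$X^\pi(\pi')-X^\pi(\pi)\le12\eta\,d(\pi,\pi').\tag{8}$$

As $X^\pi\in\mathcal H$, at most $n^{K_1}$ members of $\mathcal S$ lie within distance $\delta_0/(12\eta)=\sqrt{nL}/(12K_2)$ of any $\pi\in\mathcal S$. Greedily choose $n$ members whose mutual distances exceed this.

Suppose $\pi'\in\mathcal S$ has gap $x\delta_0$ in $X$. By (3), $d(\pi^+,\pi')\le C\sqrt{pnL}\,(1+\sqrt x)$. Then (8), with $\pi=\pi^+$, gives

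$$x\le1+CK_2\sqrt p\,(1+\sqrt x).$$

So $x\le K$ for some constant $K=K(p)$, and all mutual distances are $O(\sqrt{nL})$.

Finally, shuffle. A tame $Y$ has only polynomially many assignments of gap at most $K\delta_0$. By Lemma 9 and a union bound, all pairs of them at distances in $[\sqrt nL^{1/3},n^{0.6}]$ become unrelated, except with probability $n^{O(1)}e^{-L^2}$. ∎

**Remark.** Apply (7) and (8) to the family of all assignments, with $\mathcal H=\{\mathrm{AP}\le3n\}$ and $\eta=n^{-0.9}$. Together with (3), they show that w.h.p. at least $e^{cn^{0.1}}$ assignments have gap $O(n^{-0.3})$. In the units of [BF], this gap is $O(n^{-1.3})$. This appears incompatible with their quasi-polynomial enumeration of near-optimal assignments. It is the reason we branch on short cycles before enumerating. Theorem 1 does not depend on this remark.

## 7. Counting primary nodes

Consider the whole tree generated by rule 2. Its *leaves* are the nodes whose optimum has no cycle of length at most $\ell_*=\ell(5/4)$. Put $z^*=Z^++L^2/\sqrt n$. By Lemmas 3 and 4 and Proposition 8, w.h.p. $z^*\le\mathrm{AP}+L\le2n$. By locality, $X$ and $\bar X$ then have the same nodes of value at most $z^*$. We work with the tree of $\bar X$.

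Consider a node reached by forbidding $e_1,\dots,e_k$ in turn. Let $z_0\le\dots\le z_k$ be the values along its branch. Let $m_j$ be the least power of two that is at least the length of each of the first $j$ cycles branched on. Give the node the *weight*

$$\exp\Big(-100\sum_{j=1}^km_j(z_j-z_{j-1})\Big).$$

**Lemma 11.** There is an absolute constant $p_0$ such that w.h.p. every primary node of value at most $z^*$ has weight at least $n^{-p_0}$.

**Proof.** If $m_j=m$, then one of the first $j$ optima on the branch has no cycle of length at most $m/2$. So $z_{j-1}\ge A_{m/2}$, where $A_{1/2}=\mathrm{AP}$. Hence

$$\sum_jm_j(z_j-z_{j-1})\le\sum_{m=2^t<2\ell_*}m\,(z^*-A_{m/2})^+ .$$

For $a\ge2$ in $\mathcal I$, Lemma 4(1) and Proposition 8 give $z^*-A_{\ell(a)}\le2L^{a+0.1}/\sqrt n$. So the terms with $\ell(a)<m/2\le\ell(a-\frac34)$ sum to at most $8L^{0.85}$. The terms with $m/2\le\ell(38)$ sum to at most $8L^{0.1}+4\sum_j|Q_j|\Delta_j$. By Lemma 3, the total is at most $CL$. ∎

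From now on, "good" refers to $p=p_0+2$, and $K$ is the corresponding constant in Proposition 10.

**Proposition 12.** W.h.p. there are at most $n^{p_0+1}$ primary nodes of value at most $z^*$, and the matrix $\bar X-\{e_1,\dots,e_k\}$ of each is good.

**Proof.** An entry of $\bar X$ has density at most $1/n$ on $[0,n]$, and it is infinite with probability greater than $1/3$. So for distinct arcs $e_1,\dots,e_k$ and any $F\ge0$,

$$\mathbb E\big[F(\bar X);\ \text{all }\bar X_{e_j}<\infty\big]\le\Big(\frac3n\Big)^k\,\mathbb E\Big[\int_{[0,n]^k}F(\bar X^{x})\,dx;\ \text{all }\bar X_{e_j}=\infty\Big],$$

where $\bar X^x$ has $x_j$ inserted at $e_j$.

Fix $k$ and $m_1,\dots,m_k$. Let $F$ be the weight if $(e_1,\dots,e_k)$ is a node with these parameters, and zero otherwise. Sum the inequality over all arc sequences. On the right side, **the node's matrix is the random matrix $\bar X$ itself**. Its ancestors are obtained by inserting $e_k,e_{k-1},\dots,e_1$.

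Fix the matrix at depth $j$, and consider the sum over $e_j$ and the integral over $x_j$. The parent's optimum must be the cheapest assignment containing $e_j$, and $e_j$ must lie on a cycle of length at most $m_j$ in it. So there are at most $N_{m_j}$ choices of $e_j$. For each, $z_j-z_{j-1}$ is nonnegative and equals a constant minus $x_j$. This step therefore contributes a factor of at most

$$\frac3n\,N_{m_j}\int_0^\infty e^{-100m_jy}\,dy=\frac{3N_{m_j}}{100\,nm_j}.$$

The factor is at most $1/4$ if the matrix at depth $j$ is good, and at most $n$ in any case. Apply this for $j=1,\dots,k$ in that order, including in $F$ any desired conditions on goodness.

There are at most $2^k\sqrt n$ nondecreasing sequences $(m_1,\dots,m_k)$ of powers of two below $2\ell_*$. So the nodes whose entire branch is good have expected total weight at most

$$\sum_k2^k\sqrt n\,4^{-k}=2\sqrt n .$$

The non-root nodes that are the first non-good node on their branch have expected total weight at most

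$$O(n^{-p})\sum_{k\ge1}2^k\sqrt n\cdot n\cdot4^{-(k-1)}=o(n^{-p_0}).$$

The root is good w.h.p. Markov's inequality and Lemma 11 finish the proof. ∎

## 8. Proof of Theorem 1

**Step 1: $\pi^+$ is feasible in a good leaf.** Let $\varrho$ be the fraction of depots $v\in[s_*]$ whose path in $\pi^+$ has $|S_v|\le\ell_*$. By (2), $\mathbb E\varrho=o(1)$.

Given the path lengths, the return map is uniform in its parity class. So it has a cycle consisting only of such depots with probability at most $2\varrho$. Thus w.h.p. $\pi^+$ has no cycle of length at most $\ell_*$.

Such an assignment remains feasible in some child at each application of rule 2. Hence $\pi^+$ is feasible in a leaf. That leaf has value at most $Z^+$, so it is good by Proposition 12.

**Step 2: every leaf has value at least $Z^+-\delta_0$.** Let $\pi^\circ$ be the cheapest assignment with no cycle of length at most $\ell_*$. It is feasible in some leaf, and so it is that leaf's optimum. Its cost is at most $Z^+$ by Step 1. So w.h.p. the leaf is good, and $\pi^\circ$ has at most $L^2$ cycles.

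The law of $\pi^\circ$ is invariant under relabelling the cities. Given its cycle lengths, some cycle misses $[s(5/4)]$ with probability at most

$$L^2e^{-\ell_*s(5/4)/n}\le L^2e^{-L^{0.05}}=o(1).$$

By Proposition 8, w.h.p. every leaf therefore has value at least

$$X(\pi^\circ)\ge Z_{s(5/4)}\ge Z^+-\delta_0 .$$

**Step 3: $\mathrm{OPT}\le Z^++K\delta_0$.** Apply (G3) to the leaf of Step 1. W.h.p. $\mathcal F^+$ has $n$ pairwise unrelated members $\sigma_1,\dots,\sigma_n$ of cost at most $Z^++K\delta_0$. Choose them as a function of $X$.

Write $s=s_*$ and $R=[s]$. Permute the columns in $R$ by an independent uniform even permutation $\rho$. This preserves the law of $X$ and the value $Z^+$. The assignment $\rho\sigma_i$ is a tour exactly when $\rho\sigma_i^R$ is an $s$-cycle, which has probability $2/s$.

For $i\ne j$, the even permutation $(\sigma_i^R)^{-1}\sigma_j^R$ moves at least $s(1-L^{-1/4})$ points. By Zagier's bound, $\rho\sigma_i$ and $\rho\sigma_j$ are both tours with probability at most

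$$\frac4{s^2(1-L^{-1/4})}=(1+o(1))\Big(\frac2s\Big)^2 .$$

Since $2n/s\to\infty$, Chebyshev's inequality shows that w.h.p. some $\rho\sigma_i$ is a tour. This proves Step 3.

**Step 4: running time and gap.** The algorithm removes only nodes of value at most $\mathrm{OPT}\le z^*$. By Proposition 12, at most $n^{p_0+1}$ of them are primary.

The secondary descendants of a given leaf have distinct optima. By Steps 2 and 3, those that are removed have gap at most $(K+1)\delta_0$ in the leaf's matrix. By (G1) and (3), there are at most $n^{Cp+K+1}$ of them. All these constants are absolute, so the running time is at most $n^{K_0}$ w.h.p.

Step 3, Proposition 8 and Lemma 4(1) also give, w.h.p.,

$$\mathrm{OPT}-\mathrm{AP}\le A_{\ell(38)}-\mathrm{AP}+o(1)=\sum_j\Delta_j+o(1).$$

This is bounded in probability by Lemma 3. Undoing the scaling proves both parts of the theorem for exponential costs.

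**Step 5: general distributions.** We may assume $\beta\le1$. Multiply all costs by $\kappa n$, which does not affect the algorithm. On $[0,L^3]$, an entry now has density $n^{-1}\big(1+O((L^3/n)^\beta)\big)$, as does an exponential of mean $n$.

Cap both variables at $L^3$. The squared Hellinger distance between the capped laws is $O((L^3/n)^{1+2\beta})=o(n^{-2})$. This quantity is subadditive over products. So the two matrices can be coupled to agree, w.h.p., wherever either entry is at most $L^3$.

By locality, they then have the same assignments of gap at most $L^3/2$, with the same costs. They therefore have the same AP, the same OPT, and the same nodes of value at most OPT. Both conclusions transfer. ∎
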